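\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\def\proof{\noindent{\sl Proof.}\ }
\def\qed{\hfill$\square$\medskip}
\def\RR{{\rm R}}
\def\BB{{\sf B}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\gl{\mathfrak{gl}}
\def\ot{\otimes}
\def\ep{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{center}
{\LARGE\bf Quasiparticle formula for operator entanglement\\[2mm]
in $\gl(m|n)$-invariant spin chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We calculate, to leading order at large distances and times, the von Neumann entanglement of the evolution operator of the spin chain associated with the super-Yangian $Y(\gl(m|n))$. This family contains the Heisenberg chain, the $SU(N)$ chains and the supersymmetric t-J model. For arbitrary finite unions of intervals the answer is given by the quasiparticle formula. For these chains this proves the infinite temperature case of a conjecture of Lagnese, Calabrese and Piroli. We also prove that the entanglement of every local operator in the Heisenberg picture is $o(t)$. The string hypothesis is not used.
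\end{abstract}

\section{Introduction}

The Nested Bethe Ansatz \cite{KR} gives access to the spectrum of integrable chains with a symmetry of higher rank. For models based on $\gl(m|n)$, explicit Bethe vectors and the action of the monodromy matrix on them were obtained in \cite{HLPRS}, as a step towards form factors and correlation functions. Passing from such formulas to the dynamics at large times is difficult, because one has to sum over exponentially many Bethe states. What is believed about this regime rests mostly on the picture of stable quasiparticles, which move with dressed velocities and carry correlations with them.

A sharp form of this picture concerns entanglement. It was proposed for conformal theories in \cite{CC}, and turned into a quantitative conjecture for Bethe ansatz solvable models in \cite{AC}. The entropy should be obtained by counting quasiparticles, each weighted with its Yang--Yang entropy. In \cite{LCP} this formula was conjectured for the thermofield double state. At infinite temperature that state is the evolution operator $e^{itH}$ itself, so the conjecture describes how the dynamics transports quantum information, with no reference to an initial state. Formulas of this kind have been derived for free fermions \cite{FC} and for the Rule~54 automaton \cite{KB}. For the Heisenberg chain and its higher rank analogues we know only of numerical tests and of heuristic arguments such as the space-time duality of \cite{BKALC}.

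A related question concerns a local operator $O(t)=e^{itH}Oe^{-itH}$. Its entanglement is expected to grow linearly in a chaotic chain, while logarithmic growth was conjectured for integrable ones \cite{PZ,ADM}. The logarithmic bound is proved for Rule~54 \cite{ADM}, but there is also an integrable circuit with growth of order $\sqrt t$ \cite{Po}. For the Heisenberg chain we are not aware of any published bound better than $O(t)$.

Here we prove the infinite temperature quasiparticle formula for all $\gl(m|n)$ chains, and show that the entanglement of $O(t)$ is $o(t)$. Precise statements are in section~\ref{main}. We do not treat finite temperature, and we do not decide whether the growth for $O(t)$ is logarithmic.

Our method is to regard time evolution as a displacement of the entanglement cut across lines of an inhomogeneous vertex model, and then to vary the rapidities of these lines. At a small cost in entropy, many equal lines can be replaced by conjugate pairs lying close to the fusion point. Such a pair almost splits into the two terms of the T-system. The choice between these terms is the occupation number of one quasiparticle mode. We prove that this mode moves with a definite velocity, remove it, and repeat the procedure with the remaining lines.

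Several ingredients are adapted from elsewhere. The pairs are analogues of the complementary series of $GL(n)$ \cite{Ta}, and the way we produce them imitates the Frostman shift of an inner function. Holes serve as inhomogeneities in the higher level Bethe ansatz \cite{DL}. String densities appear as boundary values of fused transfer matrices in \cite{IQDB}. Commuting light-cone channels were studied in \cite{CHL}.

Section~\ref{model} defines the model and the densities, and states the results. Section~\ref{exch} introduces pairs and cuts. The central calculation occupies section~\ref{calc}. In section~\ref{ham} we pass to the Hamiltonian evolution and give examples. One eigenvalue is calculated in Appendix~\ref{appA}.

\section{The model and the quasiparticle densities}\label{model}

\subsection{Graded space and notation}

Let $V=\mathbb{C}^{m|n}$ have dimension $d=m+n\ge2$ and an orthonormal basis $e_i$ with parities $[i]$. Put $P(e_i\ot e_j)=(-1)^{[i][j]}e_j\ot e_i$. Tensor products and traces are the ordinary ones, so the grading enters only through $P$. We write $\Tr$ for the trace, $\tr$ for the normalized trace, $\|X\|$ for the operator norm, and $\|X\|_2^2=\tr X^*X$.

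On the space $\mathcal H=V^{\ot 2L}$, with positions $-L<j\le L$, we consider
\begin{equation}
H=\sum_{-L<j<L}P_{j,j+1}.
\end{equation}
After normalization, an operator $Y\ne0$ is a unit vector in $\mathcal H\ot\mathcal H^*$. We call the two factors \emph{ket} and \emph{bra}. For $I,J\subset\mathbb R$, let $S_L(Y;I,J)$ be the von Neumann entropy of the subsystem formed by the ket positions in $I$ and the bra positions in $J$.

\subsection{Rectangular diagrams and densities}

A \emph{type} is a pair $K=(a,s)$ of positive integers with $a\le m$ or $s\le n$. Let $V_K\subset V^{\ot as}$ be the irreducible $\gl(m|n)$-module whose Young diagram has $a$ rows of length $s$ \cite{BR}, and let $d_K=d_{a,s}$ be its dimension. For $as=0$ the module is $\mathbb C$, and for $a>m$, $s>n$ it is zero. One has $d_{a,s}^2=d_{a,s+1}d_{a,s-1}+d_{a+1,s}d_{a-1,s}$. Define
\begin{equation}
p_K=\frac{d_{a,s+1}d_{a,s-1}}{d_{a,s}^2},\qquad h_K=h(p_K),\qquad h(p)=-p\log p-(1-p)\log(1-p).
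\end{equation}

A \emph{line} $K(\zeta)$ is the space $V_K$ with a rapidity $\zeta\in\mathbb C$. It is \emph{real} if $\zeta$ is real. We denote a collection of lines by a formal sum, and put
\begin{equation}
W_K(\theta)=(a,s+1)(\theta)+(a,s-1)(\theta),\qquad W'_K(\theta)=(a+1,s)(\theta)+(a-1,s)(\theta),
\end{equation}
omitting empty diagrams. A \emph{measure} will mean a finite signed measure $\mu=(\mu_K)$ on the set of real lines, involving finitely many types. A real line is identified with its unit mass. Define a linear map $\BB$ on measures by
\begin{equation}
\BB K(\xi)=\int\omega(\theta-\xi)\big(p_KW_K(\theta)+(1-p_K)W'_K(\theta)\big)d\theta,\qquad
\omega(\theta)=\frac1{2\cosh\pi\theta},
\end{equation}
and set
\begin{equation}\label{rho}
\rho_K(\theta;\mu)=\sum_{g\ge0}\big(\omega*(\BB^g\mu)_K\big)(\theta),\qquad
\cE(\mu)=\sum_Kh_K\int|\rho_K(\theta;\mu)|\,d\theta .
\end{equation}

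Since $\int\omega=1/2$, the map $\BB$ describes a killed random walk. Under it $a+s$ performs a simple symmetric walk, and killing occurs at the latest when $a+s=1$. Hence the first series in \eqref{rho} converges uniformly, together with its derivative, and the mass of $\BB^g\mu$ is $O(g^{-1/2})$. Put $\|\mu\|=\int\log d_K\,d|\mu|$. As $d_{a,s}$ grows polynomially,
\begin{equation}\label{decay}
\|\BB^g\mu\|\to0\qquad(g\to\infty).
\end{equation}
The definition of $p_K$ gives $\|K(\xi)\|=h_K/2+\|\BB K(\xi)\|$. Iterating this we find
\begin{equation}\label{sumrule}
\cE(\mu)\le\|\mu\|,\qquad\text{with equality for }\mu\ge0 .
\end{equation}

Write $V(\xi)$ for the line of type $(1,1)$, and put
\begin{equation}
\rho_K(\theta)=\rho_K(\theta;V(0)),\qquad v_K(\theta)=\rho'_K(\theta)/\rho_K(\theta).
\end{equation}
The functions $\rho_K$ are even and satisfy
\begin{equation}\label{BT}
\rho_{a,s}=\delta_{a,1}\delta_{s,1}\,\omega+\omega*\sum_\pm\big(p_{a,s\pm1}\rho_{a,s\pm1}+(1-p_{a\pm1,s})\rho_{a\pm1,s}\big).
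\end{equation}
These are the Bethe--Takahashi equations at infinite temperature \cite{Tak}. In that language $\rho_K$ is the total density of strings and holes, $1-p_K$ is the filling, $h_K\rho_K$ is the Yang--Yang entropy density, and $v_K$ is the dressed velocity. The proofs do not rely on this interpretation.

\subsection{Main results}\label{main}

\begin{theorem}\label{th1}
Let $I,J$ be finite unions of bounded intervals, and let $t\in\mathbb R$. Then
\begin{equation}\label{QP}
\lim_{\lambda\to\infty}\frac1\lambda\lim_{L\to\infty}S_L\big(e^{i\lambda tH};\lambda I,\lambda J\big)
=\sum_Kh_K\int\rho_K(\theta)\,\big|(I+tv_K(\theta))\,\triangle\, J\big|\,d\theta,
\end{equation}
where $|\cdot\triangle\cdot|$ is the length of the symmetric difference.
\end{theorem}

For $I=J=[0,\ell]$ the last factor is $2\min(|tv_K|,\ell)$. This is the conjecture of \cite{LCP} at infinite temperature, with $t$ the sum of the evolution times of the two copies. Formula \eqref{QP} also shows that the mutual information between ket and bra regions is additive in each region at leading order. Thus the tripartite information, used in \cite{HQRY} to measure scrambling, is $o(\lambda)$.

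\begin{theorem}\label{th2}
Let $O\neq0$ be a fixed operator acting on finitely many positions. Then
\begin{multline}\label{half}
\lim_{L\to\infty}S_L\big(e^{itH}Oe^{-it'H};(-\infty,x],(-\infty,x']\big)\\
=\sum_Kh_K\int\rho_K(\theta)\,\big|x-x'+(t-t')v_K(\theta)\big|\,d\theta+o\big(|x|+|x'|+|t|+|t'|\big).
\end{multline}
In particular, the entanglement of $e^{itH}Oe^{-itH}$ across a cut at $x=O(t)$ is $o(t)$.
\end{theorem}

\section{Exchange operators and cuts}\label{exch}

\subsection{Fused $\RR$-matrices}

We use two standard facts about fusion.

\medskip\noindent{\bf (F1)} \cite{KRS,Ma,DGZ}. Let $K=(a,s)$ and $K'=(a',s')$. The product $V_K\ot V_{K'}$ is multiplicity free. Its components are labelled by the Young diagrams $\kappa$ with at most $\min(a,a')$ rows and $\min(s,s')$ columns, $\kappa$ being the part of the component's diagram below row $\max(a,a')$. Let $\Pi_\kappa$ be the orthogonal projections, some of which may vanish, and let $P$ be the graded flip. The exchange operator $K(\zeta)\ot K'(\zeta')\to K'(\zeta')\ot K(\zeta)$ is
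\begin{equation}\label{R}
\RR_{K,K'}(u)=P\sum_\kappa\Pi_\kappa\prod_{(b,c)\in\kappa}\frac{iu-l_{bc}}{iu+l_{bc}},\qquad
l_{bc}=\frac{s+s'+|a-a'|}2+b-c,
\end{equation}
where $u=\zeta-\zeta'$. These operators satisfy the Yang--Baxter equation, and
\begin{equation}\label{unit}
\RR_{K',K}(-u)\RR_{K,K'}(u)=1,\qquad \RR_{K,K'}(u)^*=\RR_{K',K}(-\bar u),\qquad \RR_{K,K}(0)=1 .
\end{equation}
Note that $l_{bc}\ge3/2$, with the single exception $l_{1s}=1$ for $K=K'$.

\medskip\noindent{\bf (F2)} (The T-system \cite{He,KNS,LM}.) The Yangian module $K(\theta-\frac i2)\ot K(\theta+\frac i2)$ has the submodule $\ker\RR_{K,K}(-i)$. This submodule is isomorphic to the product of the lines of $W'_K(\theta)$, and the quotient is isomorphic to the product of the lines of $W_K(\theta)$. Under these isomorphisms, exchange with any further line becomes a scalar multiple of the corresponding product of operators \eqref{R}.

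\medskip
It suffices to know (F1) and (F2) for $\gl(N)$ with large $N$. By Schur--Weyl duality they are then identities in group algebras of symmetric groups, so they hold in the representation generated by our $P$.

By the Yang--Baxter equation and \eqref{unit}, a product of exchanges depends only on the initial and final sequences of lines. We write $\RR_{M,N}:M\ot N\to N\ot M$ for the exchange of two sequences. In particular $\RR_{M,M}=1$.

Call $X\in\End M$ \emph{transparent} if $\RR_{M,N}(X\ot1)=(1\ot X)\RR_{M,N}$ for every real line $N$. If $M$ consists of real lines, the same identity follows for $N=M$, and it reads $X\ot1=1\ot X$. In that case transparent operators are scalar.

\subsection{Pairs and their splitting}

Fix a type $K$. For $z=\theta+i\ep$ with $0<\ep\le1/2$, define the \emph{pair}
\begin{equation}
C(z)=K(\bar w)\ot K(w),\qquad w=\theta+i(\tfrac12-\ep).
\end{equation}
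By (F1), the operator
\begin{equation}\label{G}
G=\RR_{K,K}(\bar w-w)=\sum_\kappa\Pi_\kappa\prod_{(b,c)\in\kappa}\frac{l_{bc}-1+2\ep}{l_{bc}+1-2\ep}
\end{equation}
is positive definite. A \emph{site} is a real line or a pair. A pair with $\ep=1/2$ is identified with two real lines.

Taking the adjoint of an exchange operator inverts it and conjugates the rapidities. By the Yang--Baxter equation, $G$ intertwines a pair with its conjugate. Hence all exchanges of sites are unitary when each pair carries the scalar product defined by $G$. We restore the standard scalar product by conjugating with $G^{1/2}$ on each pair. This \emph{unitary gauge} is understood unless we refer to the \emph{rational gauge} of \eqref{R}.

Let $1-\sigma$ be the orthogonal projection onto the kernel of $G$ at $\ep=0$. Abbreviate $W=W_K(\theta)$ and $W'=W'_K(\theta)$. By (F2), $\tr\sigma=p_K$.

\begin{proposition}\label{split}
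{\rm(i)} The image and the kernel of $\sigma$ can be unitarily identified with $W$ and $W'$ so that the following holds for every real line $N$. As $\ep\to0$, the operator $\RR_{C(z),N}$ tends to the direct sum of $\RR_{W,N}$ and $\RR_{W',N}$, each multiplied by a phase.

{\rm(ii)} Reordering the factors gives
\begin{equation}\label{Qj}
(W\oplus W')^{\ot\ell}=\bigoplus_jQ_j\ot W^{\ot j}\ot W'^{\ot(\ell-j)},\qquad\dim Q_j=\binom\ell j .
\end{equation}
The operators transparent for the limiting exchanges form the algebra $\cN_\ell=\bigoplus_j\End Q_j$, where zero summands of \eqref{Qj} are omitted.
\end{proposition}

\proof Write $G^{1/2}=G_0(\sigma+\sqrt\ep\,(1-\sigma))$, where $G_0$ is regular and invertible at $\ep=0$. In the rational gauge, the block of $\RR_{C,N}$ from $\ker\sigma$ to the image of $\sigma$ is $O(\ep)$ by (F2). So in the unitary gauge both off-diagonal blocks are $O(\sqrt\ep)$, and the limit exists, locally uniformly in the rapidity of $N$. Its first diagonal block is unitary and equals $c_N(1\ot\phi^{-1})\RR_{W,N}(\phi\ot1)$, with $\phi$ independent of $N$. Determinants give $|c_N|=1$. Then $\phi\phi^*$ is transparent, hence scalar. The same applies to the second block, which proves (i).

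The transparent operators form a $*$-algebra containing $\cN_\ell$. In this algebra the projection onto a given word in $W,W'$ is minimal, because a word consists of real lines. It remains to show that words with different $j$ are inequivalent. Take $N=V(\xi)$ and let $\xi\to\infty$. By \eqref{R} the exchange is $P(1+\xi^{-1}(c_1+c_2\Omega)+O(\xi^{-2}))$. Here $c_2\ne0$, and $\Omega$ is the sum of the transpositions of $N$ with all other factors $V$. A transparent operator thus commutes with $\Omega$, and so preserves $\gl(m|n)$-weights. An equivalence between words with different $j$ would then force the characters of $W$ and $W'$ to coincide. This is impossible, since they are sums of disjoint sets of hook Schur functions, and these functions are linearly independent \cite{BR}. \qed

\subsection{Cuts and their entropy}

Let $M$ be a finite multiset of sites. We identify the tensor products of its sites in all orders by the exchange operators, and denote the resulting Hilbert space by $M$ too. Every decomposition $M=M_-+M_+$ gives a factorization $M=M_-\ot M_+$ into a left and a right part.

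Consider the algebras $\End M$ with a marked left part $M_-$. Adding sites at the far left and far right, by $X\mapsto1\ot X\ot1$, makes them a directed system. Its union is an algebra $\cA=\cA_-\ot\cA_+$ with trace $\tr$. Distances in $\cA$ refer to $\|\cdot\|_2$.

A \emph{cut} $\nu$ is a finite integer combination of sites. For large enough $M_\pm$ it defines the factorization $M=(M_-+\nu)\ot(M_+-\nu)$, and hence left and right subalgebras $\cA^\nu_\pm\subset\cA$. Let $U_\nu$ be the map which keeps an operator on $M$ and changes the marking $M_-$ to $M_--\nu$. It is a trace preserving automorphism of $\cA$, and
\begin{equation}
U_\nu U_{\nu'}=U_{\nu+\nu'},\qquad U_\nu\cA_\pm=\cA_\pm^\nu .
\end{equation}

Fix $O\in\cA$, supported on lines $V(0)$, with $\|O\|_2=1$. Regard it as a vector in $M\ot M^*$. Cut the ket at $\nu$ and the bra at $\nu'$, and define
\begin{equation}\label{Spm}
\begin{split}
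S_+(\nu,\nu')&=\Ent(\text{left ket, left bra}),\\
S_-(\nu,\nu')&=\log\dim M-\Ent(\text{left ket, right bra}),
\end{split}
\end{equation}
where $\Ent$ is the von Neumann entropy. Both are independent of $M$. Below $S$ denotes either of them. Moving one tensor factor changes an entropy by at most the logarithm of its dimension. Hence, for any site $N$,
\begin{equation}\label{Lip}
|S(\nu+N,\nu')-S(\nu,\nu')|\le\log\dim N .
\end{equation}
Replacing $O$ by $O^*$ interchanges $\nu$ and $\nu'$, so statements about $\nu$ apply to $\nu'$ as well.

Let $\lambda$ run through a sequence tending to infinity. We write $\nu/\lambda\to\mu$ if $\nu=A-B$, where $A,B$ are $\lambda$-dependent multisets of real lines from a fixed finite set of types, and $A/\lambda$, $B/\lambda$ converge weakly to finite measures with difference $\mu$.

\begin{proposition}\label{scaling}
If $\nu/\lambda\to\mu$ and $\nu'/\lambda\to\mu'$, then $S(\nu,\nu')/\lambda\to\cE(\mu-\mu')$.
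\end{proposition}

The next section is devoted to the proof.

\section{Calculation of the entropy}\label{calc}

\subsection{From real lines to pairs}

Let $\Sigma$ be the strip $|\im\zeta|<1/2$. We use the following bound \cite{AMV}. If a bipartite pure state evolves under a Hamiltonian $\mathsf h$ acting on one $q$-dimensional factor of each party, then its entanglement changes at a rate at most $c\|\mathsf h\|\log q$.

\begin{proposition}\label{holo}
Let $\nu=\nu_0+D$, where $D$ consists of sites of type $K$, built from the lines $K(\zeta_j)$. There is a function $f$, depending on $\nu,\nu'$ and holomorphic in $\Sigma$, such that
\begin{equation}
dS(\nu,\nu')=\sum_jf(\zeta_j)\,d\zeta_j,\qquad|f(\zeta)|\le\frac{c_K}{\dist(\zeta,\partial\Sigma)},
\end{equation}
for all variations of the sites of $D$ at the given point. The constant $c_K$ is independent of $\nu$ and $\nu'$.
\end{proposition}

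\proof Consider $S_+$, and let $\varrho$ be the reduced density matrix. Let $\RR_\nu,\RR_{\nu'}$ be the reorderings defining the two cuts. Then $\varrho$ is a partial trace of the idempotent built from the vector $\RR_\nu O\RR_{\nu'}^{-1}$ and the covector $\RR_{\nu'}O^*\RR_\nu^{-1}$. The moments $\Tr\varrho^q$, $q\ge1$, are therefore gauge independent. In the rational gauge they make sense when lines with arbitrary rapidities in $\Sigma$ are added to $\nu$ or subtracted from it. They are rational in these rapidities, and have no poles there by \eqref{R}. An added line and a subtracted line cancel when they are equal. Indeed, this is true for real rapidities, and hence identically.

The entropy is the sum of $-x^2\log x^2$ over the Schmidt coefficients $x$. This function is even and $C^1$. So the entropy is a $C^1$ function of the vector, and its differential involves only the derivatives at the nonzero Schmidt coefficients. Choose an even polynomial without constant term which has the same derivatives at these finitely many points. We obtain a linear combination $F$ of moments with $dF=dS$ at the given vector. This remains true when $M$ is enlarged. Put
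\[
f(\zeta)=\partial_{\zeta'}F\big(\nu+K(\zeta')-K(\zeta)\big)\big|_{\zeta'=\zeta}.
\]
This function is holomorphic in $\Sigma$, and cancellation gives $\partial F/\partial\zeta_j=f(\zeta_j)$.

To bound $f$, let $C$ and $C_t$ be the pairs with upper rapidities $w$ and $w+\alpha t$, where $|\alpha|=1$. By cancellation again,
\begin{equation}\label{der}
\partial_tS(\nu+C_t-C,\nu')\big|_{t=0}=\alpha f(w)+\bar\alpha f(\bar w).
\end{equation}
Up to unitaries on the two sides, this change of the cut consists in applying $\RR_{C,C_t}$ across it. In the rational gauge $\RR_{C,C_t}$ is a product of four exchanges, which at $t=0$ equal $G,1,1,G^{-1}$. By \eqref{G} its derivative is $O(1/\ep)$, where $\ep=\dist(w,\partial\Sigma)$. The logarithmic derivative of $G^{1/2}$ is also $O(1/\ep)$. So in the unitary gauge the derivative is similar to a matrix of norm $O(1/\ep)$. Being anti-Hermitian, it has norm $O(1/\ep)$ itself. By \cite{AMV}, \eqref{der} is $O(1/\ep)$ for every $\alpha$. This bounds $f(w)$ and $f(\bar w)$, and real points follow by continuity.

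For $S_-$ use $(\dim M)\varrho$ and $\Tr/\dim M$ in place of $\varrho$ and $\Tr$. The moments are then independent of $M$, and the argument is unchanged. \qed

\begin{proposition}\label{frost}
Let $k$ be even, $r>0$ and $\xi\in\mathbb R$. Let $D$ consist of the $k/2$ pairs of type $K$ with upper rapidities
\begin{equation}\label{wj}
w_j=\zeta\big(e^{(i\pi(2j-1)-r)/k}\big),\quad1\le j\le k/2,\qquad\zeta(y)=\xi+\frac1\pi\log\frac{1+y}{1-y}.
\end{equation}
Then $|S(\nu+D,\nu')-S(\nu+kK(\xi),\nu')|\le c'_K\,k/(e^r-1)$ for all cuts $\nu,\nu'$.
\end{proposition}

\proof The map $\zeta$ sends the unit disc conformally onto $\Sigma$. Move the $k$ rapidities along the paths $\zeta(te^{i\pi(2j-1)/k})$, where $1\le j\le k$ and $0\le t\le e^{-r/k}$. At a given $t$ take $f$ from Proposition~\ref{holo}, and expand $f(\zeta(y))\zeta'(y)=\sum_qf_qy^{q}$. By Koebe's theorem this function is $O(1/(1-|y|))$, so Cauchy's estimate gives $|f_{q-1}|\le cq$. Summation over the $k$ directions yields
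\[
\Big|\frac{dS}{dt}\Big|=\Big|k\sum_{q\ge1}(-1)^qf_{qk-1}t^{qk-1}\Big|\le ck\sum_{q\ge1}qk\,t^{qk-1}.
\]
Now integrate over $t$. \qed

\subsection{Propagation of the occupation number}

Let $C=C(z)$ be a pair of type $K$, and regard $\End C$ as a subalgebra of $\cA_+$. For a multiset of sites $N$ put
\begin{equation}\label{T}
\cT_NX=\tr_N\big(\RR_{C,N}(X\ot1)\RR_{C,N}^{-1}\big),\qquad X\in\End C .
\end{equation}
This is the orthogonal projection of $U_{-N}X$ onto $\cA_+$. The maps $\cT_N$ are contractions, and $\cT_N\cT_{N'}=\cT_{N+N'}$. The next statement is proved in Appendix~\ref{appA}.

\begin{proposition}\label{eigen}
Let $0<p_K<1$ and $z=\theta+i\ep$, with $\ep$ small. The maps $\cT_N$ have a common Hermitian eigenvector $X(z)$, with real eigenvalues $\Lambda_N(z)$, such that
\[
X(z)\to\frac{\sigma-p_K}{\sqrt{p_K(1-p_K)}}\qquad(\ep\to0).
\]
Uniformly over real lines $N$ and over pairs $C(z')$ of type $K$,
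\begin{align}
\Lambda_N(z)&=1-4\pi\ep\,\rho_K(\theta;N)+O(\ep^2),\label{L1}\\
\Lambda_{C(z')}(z)&=\Big|\frac{z-z'}{z-\bar z'}\Big|^2\big(1-\ep\,\chi(z'-\theta)+O(\ep^2)\big).\label{L2}
\end{align}
Here $\chi$ is bounded and uniformly continuous for $0\le\im z'\le1/2$, and nonnegative on the real axis.
\end{proposition}

Fix a free ultrafilter on the sequence of scales $\lambda$. Limits in $\lambda$ in the rest of this section are taken along it. Given $\lambda$-dependent numbers $\theta_\lambda\in\mathbb R$ and $k\to\infty$, we use square brackets for the rescaled variable:
\[
C[z]=C(\theta_\lambda+z/k),\qquad X[z]=X(\theta_\lambda+z/k),\qquad\Lambda_N[z]=\Lambda_N(\theta_\lambda+z/k).
\]
The point $z$ may depend on $\lambda$, provided it converges in the open upper half-plane. It is then denoted by its limit.

We say that a $\lambda$-dependent multiset $N$ has \emph{symbol} $b$ if $b$ is an inner function of the upper half-plane and $\Lambda_N[z]\to|b(z)|^2$ for all $z$. Symbols multiply when multisets are added. By \eqref{L2}, $C[z']$ has the symbol $b_{z'}(z)=(z-z')/(z-\bar z')$. By \eqref{L1}, a multiset $N$ of $O(k)$ real lines has the symbol
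\begin{equation}\label{symb}
e^{iyz},\qquad y=\lim2\pi\rho_K(\theta_\lambda;N)/k .
\end{equation}
Let $H^2_\pm\subset L^2(\mathbb R)$ be the Hardy spaces. Let $\psi_z\in H^2_+$ be the unit vector proportional to $1/(x-\bar z)$.

\begin{proposition}\label{transport}
Let $0<p_K<1$.

{\rm(i)} The unitary $u=\lim\RR_{C[z],C[z']}$ belongs to $\cN_2$. Its block acting on $WW'\oplus W'W$ has off-diagonal entries of modulus $|b_{z'}(z)|$.

{\rm(ii)} If $A$ and $B$ have symbols $b_A$ and $b_B$, then
\begin{equation}\label{loc}
\lim\dist\big(U_{A-B}X[z],\cA_\pm\big)\le2\dist\big(b_A\bar b_B\,\psi_z,H^2_\pm\big).
\end{equation}
\end{proposition}

\proof By the Yang--Baxter equation $u$ is transparent, so $u\in\cN_2$. Let $\alpha$ be the squared modulus of the diagonal entries of its $2\times2$ block. Then
\[
u(\sigma\ot1)u^*=\alpha\,\sigma\ot1+(1-\alpha)\,1\ot\sigma+Z,
\]
where $Z$ interchanges $WW'$ and $W'W$. Both partial traces of $Z$ vanish. The trace over the first factor and \eqref{L2} give $1-\alpha=|b_{z'}(z)|^2$, which proves (i). The trace over the second factor gives
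\begin{equation}\label{gram}
\lim\tr\big(X[z]X[z']\big)=\alpha=1-|b_{z'}(z)|^2=\Tr(E_zE_{z'}),
\end{equation}
where $E_z$ is the rank one projection onto $\psi_z$.

Write ${\rm HS}$ for Hilbert--Schmidt operators. The $E_z$ span a dense subspace of ${\rm HS}(H^2_+)$, because a sesqui-holomorphic kernel is determined by its diagonal. By \eqref{gram}, the assignment $E_z\mapsto X[z]$ extends to an isometry $\Phi$ from ${\rm HS}(H^2_+)$ into the Hilbert space ultrapower of $\cA$. Its range lies in the ultrapower of $\cA_+$.

Let $N$ have symbol $b$, and let $Y\in{\rm HS}(H^2_+)$. By the remark after \eqref{T} and the reproducing property of $\psi_z$,
\[
\langle X[z],U_N\Phi(Y)\rangle=|b(z)|^2\Tr(E_zY)=\Tr(E_z\,bY\bar b).
\]
So $\Phi(bY\bar b)$ is the projection of $U_N\Phi(Y)$ onto the range of $\Phi$. These two vectors have the same norm, since $b$ is inner. Therefore
\begin{equation}\label{inter}
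U_N\Phi(Y)=\Phi(bY\bar b).
\end{equation}

Extend $\Phi$ by $\Phi(\bar bYb)=U_{-N}\Phi(Y)$. This is consistent because the $U_N$ commute. The union of the spaces $\bar b_z^{\,q}H^2_+$, $q\ge0$, is dense in $L^2(\mathbb R)$. We thus obtain an isometry on ${\rm HS}(L^2(\mathbb R))$ which still satisfies \eqref{inter}. Now $U_{-C[z]}X[z]\in\cA_-$, while $\bar b_z\psi_z$ is proportional to $1/(x-z)$. The projections onto these vectors span a dense subspace of ${\rm HS}(H^2_-)$. Hence $\Phi$ maps ${\rm HS}(H^2_-)$ into the ultrapower of $\cA_-$. Finally, $U_{A-B}X[z]$ is the image under $\Phi$ of the projection onto $b_A\bar b_B\psi_z$, and \eqref{loc} follows. \qed

\subsection{From pairs back to real lines}

Let $K$ be any type, and fix $\ell\ge2$. Put
\begin{equation}\label{DN}
D=C[z_1]+\dots+C[z_\ell],\qquad N=j_0W_K(\theta_\lambda)+(\ell-j_0)W'_K(\theta_\lambda),\qquad j_0=\lfloor p_K\ell\rfloor .
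\end{equation}
Let $\nu,\nu'$ be arbitrary $\lambda$-dependent cuts. Place $D$ immediately to the right of $\nu$, so that $\cN_\ell$ becomes a subalgebra of $\cA$.

\begin{proposition}\label{block}
Fix a sign $\pm$. Suppose that, in the limit, every unitary of $\cN_\ell$ is within distance $\eta$ of $\cA^{\nu'}_\pm$ and within distance $\eta$ of the commutant of $O$. Then
\begin{equation}
\lim\big|S(\nu+D,\nu')-S(\nu+N,\nu')\mp\ell h_K\big|\le c\sqrt\ell+\varepsilon_\ell(\eta).
\end{equation}
Here $c$ and the functions $\varepsilon_\ell$ depend only on $K$ and $O$, and $\varepsilon_\ell(\eta)\to0$ as $\eta\to0$.
\end{proposition}

\proof Place $N$ to the right of $D$ in the ket. The entropy in \eqref{Spm} is the entanglement between two parties. Let $Z$ be the party which does not contain the half of the bra with the chosen sign, with $D$ and $N$ excluded. Denote by $ZD$ and $ZN$ the subsystems obtained by moving $D$, respectively $N$, next to the ket part of $Z$. For both $S_+$ and $S_-$, and for both signs, definition \eqref{Spm} gives
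\[
S(\nu+D,\nu')-S(\nu+N,\nu')=\pm\big(\Ent(ZD)-\Ent(ZN)\big).
\]

Let $u\in\cN_\ell$ be unitary. The polar decomposition of its projection onto $\cA_\pm^{\nu'}$ provides a unitary $\tilde u\in\cA^{\nu'}_\pm$ with $\|uO-O\tilde u\|_2=O(\eta)$. Right multiplication by $\tilde u$ does not affect the reduced state on $ZDN$. So this state is within $O(\eta)$, in trace norm, of its average over the unitary group of $\cN_\ell$.

The conditional entropy $\Ent(ZD)-\Ent(Z)$ is uniformly continuous in the trace norm, with a modulus depending only on $\dim D$ \cite{AF}. The same holds with $N$ in place of $D$. At the cost of $\varepsilon_\ell(\eta)$ we may therefore replace the state by its average, and $\RR_{D,N}$ by its limit from Proposition~\ref{split}. The averaged state is
\[
\bigoplus_j\pi_j\,\frac{1_{Q_j}}{\dim Q_j}\ot\varrho_j,
\]
where $\varrho_j$ is a state on $ZD_jN$ and $D_j=jW+(\ell-j)W'$. In the summand $j$ the limiting exchange is $1_{Q_j}\ot\RR_{D_j,N}$, up to a phase.

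The multisets $D_j$ and $N$ differ by $O(|j-j_0|)$ real lines. As in \eqref{Lip}, the entropies of $ZD_j$ and $ZN$ in $\varrho_j$ then differ by $O(|j-j_0|)$. The entropy of a mixture of $\ell+1$ states is within $\log(\ell+1)$ of their mean entropy. Hence
\[
\Ent(ZD)-\Ent(ZN)=\sum_j\pi_j\Big(\log\binom\ell j+O(|j-j_0|)\Big)+O(\log\ell).
\]
For the nonzero summands $\log\binom\ell j=\ell h_K+O(|j-j_0|+\log\ell)$. Finally, $\pi_j$ is at most $\|O\|^2$ times the binomial probability $\binom\ell jp_K^j(1-p_K)^{\ell-j}$. So $\sum_j\pi_j|j-j_0|=O(\sqrt\ell)$. \qed

\subsection{The scaling limit}

We now prove Proposition~\ref{scaling}. Put $\bar S(\mu,\mu')=\lim S(\nu,\nu')/\lambda$. Adding a real line costs $O(1)$ by \eqref{Lip}. Shifting its rapidity by $\Delta$ costs $O(|\Delta|)$ by Proposition~\ref{holo}. It follows that $\bar S$ does not depend on the approximating cuts. It is Lipschitz for $\|\cdot\|$, and continuous under weak convergence of the positive and negative parts within a finite set of types.

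Fix a real line $K(\xi)$ and put $e=K(\xi)-\BB K(\xi)$. By \eqref{rho},
\begin{equation}\label{rhoe}
\rho_{K'}(\theta;e)=\delta_{K,K'}\,\omega(\theta-\xi).
\end{equation}
Assume that $\rho_K(\cdot\,;\mu)$ and $\rho_K(\cdot\,;\mu-\mu')$ are nonzero almost everywhere. We claim that
\begin{equation}\label{key}
\lim_{\delta\downarrow0}\frac{\bar S(\mu+\delta e,\mu')-\bar S(\mu,\mu')}\delta
=h_K\int\omega(\theta-\xi)\sgn\rho_K(\theta;\mu-\mu')\,d\theta .
\end{equation}

\paragraph{Replacement of the lines.}
Fix parameters $r,\Theta,\ell,\gamma$. Take
\[
\nu/\lambda\to\mu-\delta\,\BB K(\xi),\qquad\nu'/\lambda\to\mu',\qquad k/\lambda\to\delta,
\]
with $k$ even. Then $(\nu+kK(\xi))/\lambda\to\mu+\delta e$. Replace $kK(\xi)$ by the pairs \eqref{wj}, and discard those with $|{\rm Re}\,w_j-\xi|>\Theta$. Divide the rest into blocks of $\ell$ consecutive pairs, discarding an incomplete block. By Proposition~\ref{frost} and \eqref{Lip}, for large $k$ these steps change $S$ by $O(k/(e^r-1)+ke^{-\pi\Theta})$.

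By \eqref{wj}, the real parts of the pairs have asymptotic density $k\,\omega(\theta-\xi)$. Choose one block for each $\lambda$, and let $\theta_\lambda\to\theta$ be the real part of its first pair. Conformality of $\zeta$ shows that this block has the form \eqref{DN}, with
\begin{equation}\label{zj}
z_j=\frac{1-j+ir/2\pi}{\omega(\theta-\xi)},\qquad|b_{z_j}(z_{j+1})|^2=\frac{\pi^2}{\pi^2+r^2}.
\end{equation}
Replace the blocks, one at a time, by the corresponding multisets $N$ of \eqref{DN}. The final cut, divided by $\lambda$, tends to $\mu$ up to a measure of mass $O(\delta e^{-\pi\Theta}+\delta/\ell)$.

Call a block \emph{good} if both $|\rho_K(\theta_\lambda;\mu)|$ and $|\rho_K(\theta_\lambda;\mu-\mu')|$ are at least $\gamma$. Each of the other blocks costs $O(\ell)$, and their proportion tends to zero with $\gamma$. We will show that good blocks satisfy the hypothesis of Proposition~\ref{block}, with the sign of $\rho_K(\theta;\mu-\mu')$ and with $\eta=O(\delta)$. The constant in this last estimate may depend on $r,\Theta,\ell,\gamma$. If $p_K$ is $0$ or $1$, then $\cN_\ell=\mathbb C$ and there is nothing to check.

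\paragraph{Location of a good block.}
Let $\nu_j$ be the cut just before the $j$-th pair of the block, at the moment of its replacement. Up to adding and multiplying by scalars, the operators
\begin{equation}\label{gens}
U_{\nu_j}X[z_j]\quad(j\le\ell),\qquad U_{\nu_j}X[z_{j+1}]\quad(j<\ell)
\end{equation}
tend to $\sigma_j$ and $u_j^*\sigma_ju_j$. Here $\sigma_j$ is $\sigma$ acting on the $j$-th pair, and $u_j$ is the limiting exchange of the pairs $j$ and $j+1$. By Proposition~\ref{transport}(i) and \eqref{zj}, the operator $u_j^*\sigma_ju_j$ connects $WW'$ with $W'W$ by a coefficient of fixed nonzero modulus. So these limits generate $\cN_\ell$. Moreover, each unitary of $\cN_\ell$ is a polynomial in them, with degree and coefficients bounded in terms of $\ell$ and $r$. Orthogonal projections onto unital $*$-subalgebras do not increase operator norms. It therefore suffices to check the hypothesis for the operators \eqref{gens}.

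The cut $\nu_j$ is the sum of $\nu$, of $O(k)$ real lines, and of some of the retained pairs. In the rescaled variable these pairs have separated real parts, and their imaginary parts lie in a compact subset of $(0,\infty)$. The derivative of the product of their factors $b_{z'}$ is thus bounded on the closed half-plane by a constant $c(r,\Theta)$. The limit $\beta$ of these products is inner and obeys the same bound. By \eqref{L2}, the pairs together have a symbol $\beta(z)e^{iy_0z}$ with $0\le y_0=O(1)$.

Using \eqref{symb} for the real lines, we find that for the cut $\nu_j-\nu'$ the function $b_A\bar b_B$ in \eqref{loc} equals
\[
\beta(x)e^{iyx},\qquad y=2\pi\rho_K(\theta;\mu-\mu')/\delta+O(1).
\]
For $\pm y>0$, Plancherel's theorem gives
\[
\dist(e^{iyx}\beta\psi_z,H^2_\pm)\le\|(\beta\psi_z)'\|/|y|=O(\delta).
\]
So in the limit the operators \eqref{gens} are within $O(\delta)$ of $\cA_\pm^{\nu'}$, with the required sign.

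Next, for a fixed integer $q$ the operator $O$ commutes with $\cA_+^{qV(0)}$ and with $\cA_-^{-qV(0)}$. Repeat the argument with $\pm qV(0)$ in place of $\nu'$. Now $y=2\pi\rho_K(\theta;\mu)/\delta+O(1)$. For either sign of $y$, the operators \eqref{gens} are within $O(\delta)$ of the commutant of $O$.

The good block was chosen arbitrarily for each $\lambda$, so the resulting estimate is uniform over good blocks. Sum Proposition~\ref{block} over them and divide by $k$. Let $\delta\to0$, then $\gamma\to0$, then $\ell\to\infty$, and finally $r,\Theta\to\infty$. This gives \eqref{key}.

\paragraph{Iteration.}
By \eqref{rhoe}, the measure $\mu+\tau e$ satisfies the assumption of \eqref{key} for all but countably many $\tau\in\mathbb R$. The right-hand side of \eqref{key} is the derivative of $\cE(\mu-\mu')$ in the direction $e$. Hence
\[
\Gamma(\mu,\mu')=\bar S(\mu,\mu')-\cE(\mu-\mu'),
\]
being Lipschitz, is constant in every such direction. Thus $\Gamma(\mu,\mu')=\Gamma(\BB\mu,\mu')$ for finitely supported $\mu$. This extends to all $\mu$ by weak continuity, which holds for $\cE$ because $\rho_K$ is a convolution with $\omega$. Iterating, and using \eqref{decay} and \eqref{sumrule}, we get $\Gamma(\mu,\mu')=\Gamma(0,\mu')$. The same argument for $O^*$ gives $\Gamma(0,\mu')=\Gamma(0,0)=0$. Since the ultrafilter was arbitrary, Proposition~\ref{scaling} is proved. \qed

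\section{Hamiltonian evolution and explicit formulas}\label{ham}

\subsection{Half-lines}

For an operator $Y$ on $\mathcal H$ put
\[
\begin{split}
S_+(Y)&=S_L(Y;(-\infty,x],(-\infty,x']),\\
S_-(Y)&=2L\log d-S_L(Y;(-\infty,x],(x',\infty)).
\end{split}
\]
We prove that \emph{both} have the asymptotics \eqref{half}.

Let $\mathbb U_\tau$ be one period, that is two layers, of the integrable brickwork circuit \cite{VZP} with gates
\[
\RR_{V,V}(\tau)=\frac{1+i\tau P}{1+i\tau}=e^{i(P-1)\arctan\tau}.
\]
It acts on alternating lines $V(\tau)$ and $V(0)$. In each period one line of each kind crosses a given bond, in opposite directions. Regard $O$ as a fixed element of $\cA$ supported on lines $V(0)$. In the alternating chain it becomes an operator $O_\tau$ of fixed support, and $O_\tau\to O$ as $\tau\to0$.

Let $x,x'$ be even and $t,t'\in\tau\mathbb Z$. Put $Y_\tau=\mathbb U_\tau^{t/\tau}O_\tau\mathbb U_\tau^{-t'/\tau}$ and $Y_0=e^{itH}Oe^{-it'H}$. For large $L$ the gates near the ends do not affect the entropies, so that
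\begin{equation}\label{circuit}
S_\pm(Y_\tau)=S_\pm(\nu_\tau,\nu'_\tau),\qquad
\nu_\tau=\frac x2\big(V(0)+V(\tau)\big)+\frac t\tau\big(V(0)-V(\tau)\big),
\end{equation}
with $\nu'_\tau$ defined likewise by $x',t'$. Thus Proposition~\ref{scaling} already solves the problem for the circuit with any fixed $\tau$.

At fixed $L,t,t'$ we have $Y_\tau\to Y_0$ up to a phase. This limit commutes with $L\to\infty$. To see it, write each of the two evolutions as $(\mathbb U_-\ot\mathbb U_+)\mathbb V$, where $\mathbb U_-\ot\mathbb U_+$ is obtained by deleting the bond at the cut. The entropies are those of $\mathbb VO_\tau\mathbb V'^{-1}$. The circuit is generated in time $2|t|$ by a time-dependent nearest-neighbour Hamiltonian of bounded strength, and $\mathbb V$ is generated by the deleted term in the interaction picture. By the Lieb--Robinson bound \cite{LR}, $\mathbb V$ changes by $O(e^{-L})$ in norm when $L$ increases by one, uniformly in $0\le\tau\le1$. By Fannes' inequality the entropies change by $O(Le^{-L})$. Hence they converge as $L\to\infty$, uniformly in $\tau$.

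Next we compare $\tau$ with $\tau/2$. We have
\[
\nu_\tau-\nu_{\tau/2}=\frac t\tau\big(2V(\tau/2)-V(0)-V(\tau)\big)+\frac x2\big(V(\tau)-V(\tau/2)\big).
\]
In Proposition~\ref{holo}, both $f$ and $f'$ are uniformly bounded on the real axis. Moving two lines symmetrically from $\tau/2$ to $0$ and $\tau$ therefore costs $O(\tau^2)$. Moving one line by $\tau/2$ costs $O(\tau)$. Put $\lambda=|x|+|x'|+|t|+|t'|$. Summing over successive halvings, we obtain
\begin{equation}\label{trotter}
\big|\lim_{L\to\infty}S_\pm(Y_0)-S_\pm(\nu_\tau,\nu'_\tau)\big|\le c\,\tau\lambda .
\end{equation}
Rounding arbitrary $x,x',t,t'$ to the allowed values costs $O(1)$, by \eqref{Lip} and \cite{AMV}.

It is enough to consider sequences along which $(x,x',t,t')/\lambda$ converges. Apply Proposition~\ref{scaling} at fixed $\tau$, and then let $\tau\to0$. We have
\[
\rho_K(\theta;\nu_\tau)=\frac x2\big(\rho_K(\theta)+\rho_K(\theta-\tau)\big)+t\,\frac{\rho_K(\theta)-\rho_K(\theta-\tau)}\tau\ \longrightarrow\ x\rho_K(\theta)+t\rho'_K(\theta).
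\]
The convergence holds in the norm $\sum_Kh_K\|\cdot\|_{L^1}$. Indeed, $\omega'\in L^1$, and $\rho_K$ is the convolution of $\omega$ with a positive measure, the masses of these measures being summable with weights $h_K$ by \eqref{sumrule}. Together with \eqref{trotter}, this proves Theorem~\ref{th2} and its analogue for $S_-$. \qed

\subsection{Several intervals}

Let $Y=e^{i\lambda tH}$. The limit $L\to\infty$ in \eqref{QP} exists by the preceding Lieb--Robinson argument, with the bonds at all endpoints of $\lambda I$ deleted. Round the endpoints of $\lambda I$ and $\lambda J$ to integers. They divide the chain into a bounded number of cells. For unions of cells $A,B$, consider the mutual information
\[
\mathcal I(A,B)=(|A|+|B|)\log d-S_L(Y;A,B),
\]
where $|A|$ is the number of positions in $A$.

Define a function $\mathcal J(A,B)$, additive in each argument, by its values on cells:
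\[
\mathcal J(A,B)=2\sum_Kh_K\int\rho_K(\theta)\,\big|(A+\lambda tv_K(\theta))\cap B\big|\,d\theta .
\]
Here the two outer cells are read as half-lines. When $A=B$ is an outer cell this expression diverges, and we fix the value instead by
\[
\mathcal J(A,\text{chain})=\mathcal J(\text{chain},A)=2|A|\log d .
\]
These two conditions agree because $\int\rho_Kv_K\,d\theta=0$. For inner cells they hold by \eqref{sumrule}.

The difference $\Delta=\mathcal I-\mathcal J$ vanishes if one argument is empty or is the whole chain. The asymptotics of $S_+$ and $S_-$ with $O=1$ say that $\Delta=o(\lambda)$ for any two half-lines, of either orientation. Strong subadditivity gives
\[
\Delta(A\cup A',B)+\Delta(A\cap A',B)\ge\Delta(A,B)+\Delta(A',B),
\]
and likewise in the second argument. An inner cell is the intersection of two half-lines which cover the chain. So $\Delta\ge-o(\lambda)$ on pairs of cells, and then on all unions of cells. On the other hand, $\Delta(A,B)+\Delta(A^c,B)\le0$. Therefore $\Delta=o(\lambda)$. In view of \eqref{sumrule}, this is Theorem~\ref{th1}. \qed

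\subsubsection*{Examples}

By Theorem~\ref{th2}, the half-chain entanglement of $e^{itH}$ is $v_E|t|+o(t)$, where
\[
v_E=\sum_Kh_K\int|\rho_K'(\theta)|\,d\theta .
\]

\paragraph{The case $n=0$.} Only $1\le a<m$ contribute. With $q=a+s$,
\[
1-p_{a,s}=\frac{a(m-a)}{q(m+s-a)},
\]
\[
\rho_{a,s}(\theta)=\frac{m+s-a}{2\pi m}\Big(\frac1{\theta^2+(q-1)^2/4}-\frac1{\theta^2+(q+1)^2/4}\Big).
\]
To check this, take the Fourier transform and put $y=e^{-|k|/2}$. Then $\hat\omega=1/(y+y^{-1})$, and substitution shows that
\[
\hat\rho_{a,s}=\frac{m+s-a}m\Big(\frac{y^{q-1}}{q-1}-\frac{y^{q+1}}{q+1}\Big)
\]
solves the equations \eqref{BT} with $a<m$. For $k\neq0$ they form a closed contracting system in $\ell^1$, so the summable solution is unique. Consequently
\begin{equation}
v_E=\frac{16}{\pi m}\sum_{a=1}^{m-1}\sum_{s\ge1}\frac{(m+s-a)\,q}{(q^2-1)^2}\;h\Big(\frac{a(m-a)}{q(m+s-a)}\Big).
\end{equation}

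\paragraph{The case $m=2$ and $n=0$.} For the Heisenberg chain $H=\sum_jP_{j,j+1}$ this gives
\begin{equation}
v_E=\frac8\pi\sum_{q\ge2}\frac{q^2}{(q^2-1)^2}\;h(q^{-2})\approx0.849 .
\end{equation}

\paragraph{The case $m=n=1$.} Only $K=(1,1)$ contributes, with $h_K=\log2$ and $2\pi\rho_K(\theta)=1/(\theta^2+1/4)$. Then $v_E=(4/\pi)\log2$. This agrees with the free fermion value $\log2\int_{-\pi}^{\pi}|2\sin k|\,dk/2\pi$.

\appendix

\section{Calculation of the eigenvalue}\label{appA}

We prove Proposition~\ref{eigen}. Everything depends only on differences of rapidities, so we keep $\theta$ fixed.

\paragraph{The eigenvector.}
For a real line $N$, the map $\cT_N$ has a limit as $\ep\to0$ by Proposition~\ref{split}. This limit is an isometry followed by an orthogonal projection. So the common fixed vectors of the limits are the transparent operators, which are spanned by $1$ and $\sigma$. Choose finitely many real lines having this common fixed space, and let $\cT_*$ be the average of their maps $\cT_N$.

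At $\ep=0$ the map $\cT_*$ is a contraction, and $1$ is a simple eigenvalue of its restriction to traceless operators. For small $\ep$, let $X(z)$ be the normalized traceless eigenvector with the nearby eigenvalue. It can be taken Hermitian, and it has the stated limit. By commutativity it is an eigenvector of every $\cT_N$.

\paragraph{Analyticity.}
In the rational gauge, $\cT_*$ is holomorphic in $\ep$ near $0$ and has the same characteristic polynomial. Hence the spectral projection $\Pi(\ep)$ onto this eigenvector is holomorphic. Formula \eqref{T} also makes sense for a line $N=K'(\zeta)$ with complex $\zeta$, and the maps still commute by rationality. The eigenvalue is
\[
\Lambda_{K'}(\zeta)=\Tr\big(\Pi(\ep)\,\cT_{K'(\zeta)}\big).
\]
It equals $1$ at $\ep=0$, and it is real for real $\zeta$ and $\ep>0$.

Consider the domain $|\im\zeta|<3/4$, $|\ep|<\ep_0$, with $\ep_0\le1/8$ small. If $K'\ne K$, each eigenvalue in \eqref{R} has at most $as$ factors, all with $l_{bc}\ge3/2$. So $\Lambda_{K'}$ is holomorphic in this domain, and bounded uniformly in $K'$.

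If $K'=K$, the only possible poles are simple ones at $\zeta=\bar w+i$ and $\zeta=w-i$. Since $\RR_{C,C}=1$, the map $\cT_C$ kills traceless operators. Thus $|\Lambda_K(w)|^2=\Lambda_K(w)\Lambda_K(\bar w)=0$. We conclude that
\begin{equation}\label{fact}
\Lambda_K(\zeta)=\frac{(\zeta-w)(\zeta-\bar w)}{(\zeta-\bar w-i)(\zeta-w+i)}\;\Lambda^{\rm reg}(\zeta,\ep),
\end{equation}
where $w,\bar w$ stand for $\theta\pm i(\frac12-\ep)$. The function $\Lambda^{\rm reg}$ is holomorphic and bounded, and equals $1$ at $\ep=0$. The eigenvalue of a pair with upper rapidity $w'$ is $|\Lambda_K(w')|^2$. So \eqref{fact} gives \eqref{L2}, with $\chi$ bounded and uniformly continuous.

\paragraph{The first order in $\ep$.}
A trace over a module is the sum of the traces over a submodule and the quotient. For real $\xi\ne\theta$, (F2) therefore gives
\begin{equation}\label{Tsys}
\Lambda_{K'}(\xi+\tfrac i2)\,\Lambda_{K'}(\xi-\tfrac i2)=p_{K'}\Lambda_{W_{K'}(\xi)}+(1-p_{K'})\Lambda_{W'_{K'}(\xi)}.
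\end{equation}
The right-hand side is at most $1$. For $K'=K$ this shows that $\chi\ge0$ on the real axis.

Write $\Lambda_{K'}(\zeta)=1-4\pi\ep\,\varphi(K'(\zeta))+O(\ep^2)$, and extend $\varphi$ linearly to measures. By Cauchy's estimate, $\varphi$ and the remainder are uniformly bounded on real lines. By \eqref{fact}, $\varphi(K(\zeta))$ has simple poles at $\theta\pm i/2$ with residues $\pm1/2\pi i$. The function $\omega(\zeta-\theta)$ has the same poles and residues. Hence
\[
F(\zeta)=\varphi(K'(\zeta))-\delta_{K,K'}\,\omega(\zeta-\theta)
\]
is bounded and holomorphic in the closure of $\Sigma$. Since $\omega(\xi+\frac i2)+\omega(\xi-\frac i2)=0$, the first order of \eqref{Tsys} reads
\[
F(\xi+\tfrac i2)+F(\xi-\tfrac i2)=p_{K'}\varphi(W_{K'}(\xi))+(1-p_{K'})\varphi(W'_{K'}(\xi)).
\]
The Poisson formula for the strip expresses $F$ on the real axis as the convolution of the left-hand side with $\omega$. Therefore
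\[
\varphi(K'(\xi))=\delta_{K,K'}\,\omega(\theta-\xi)+\varphi(\BB K'(\xi)).
\]
Iterate this equation. The remainder tends to zero, because $\varphi$ is bounded and the mass of $\BB^gK'(\xi)$ tends to zero. Comparison with \eqref{rho} gives $\varphi(N)=\rho_K(\theta;N)$, which is \eqref{L1}. \qed

\end{document}
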